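\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}
\numberwithin{equation}{section}

\title[Final state of vacuum black holes]{Convergence to the Schwarzschild metric for large vacuum black holes in dimension $4+1$: the triaxial Bianchi IX case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the vacuum Einstein equations in dimension $4+1$ under triaxial Bianchi IX symmetry. Without any assumption on the size of the data or on the surface gravity, we prove that the exterior of every black hole converges, up to and including the event horizon, to the Schwarzschild metric whose mass is the final Bondi mass. If a weighted norm of the data is finite, the convergence has rate $1/t$.
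\end{abstract}

\maketitle

\section{Introduction}

Consider the vacuum Einstein equations $\mathrm{Ric}(g)=0$ for metrics of the form
\begin{equation}
\label{metric}
g=4e^{\omega}\,dx\,dv+\frac{r^2}{4}\sum_{i=1}^3e^{2b_i}\sigma_i^2,\qquad b_1+b_2+b_3=0.
\end{equation}
Here $\sigma_1,\sigma_2,\sigma_3$ are the standard left-invariant one-forms on $SU(2)=S^3$, and $r>0$, $\omega$ and $b=(b_1,b_2,b_3)$ are functions of $(x,v)$. The null coordinates $v$ and $-x$ increase towards the future. This is the \emph{triaxial Bianchi IX} ansatz of Bizo\'n, Chmaj and Schmidt \cite{BCS05,BCS06}. It is called biaxial when two of the $b_i$ coincide. Birkhoff's theorem does not apply to it: the function $b$ carries gravitational waves.

The scalar curvature of $\frac14\sum e^{2b_i}\sigma_i^2$ is
$$S(b)=4\sum_ie^{-2b_i}-2\sum_ie^{4b_i}.$$
Denote by $\nabla S$ its gradient in the Euclidean plane $\{b_1+b_2+b_3=0\}$. The Einstein equations are (see \cite{BCS06,DH06}, up to notation)
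\begin{gather}
\label{eq_r}
(r^3)_{xv}=e^{\omega}rS,\\
\label{eq_b}
(r^3b_x)_v+(r^3b_v)_x=-e^{\omega}r\nabla S,\\
\label{eq_omega}
\omega_{xv}=-\frac{e^{\omega}S}{r^2}+\frac{6r_xr_v}{r^2}-b_x\cdot b_v,\\
\label{Ray}
(e^{-\omega}r_x)_x=-\frac r3e^{-\omega}|b_x|^2,\qquad (e^{-\omega}r_v)_v=-\frac r3e^{-\omega}|b_v|^2.
\end{gather}
Define $N$ and the mass $m$ (twice the Hawking mass) by
$$N=e^{-\omega}r_xr_v=1-\frac{m}{r^2}.$$
The solutions with $b=0$ have constant mass. They are the five-dimensional Schwarzschild, or Tangherlini, metrics.

The final state conjecture predicts that a vacuum black hole settles down to a stationary one. In dimension $3+1$, convergence has been proved for small perturbations (see e.g. \cite{DHRT21,KS23}). For large data, the classical results concern spherically symmetric spacetimes with a massless scalar field, and are due to Christodoulou \cite{Ch87} and to Dafermos and Rodnianski \cite{DR05}.

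For the vacuum metrics \eqref{metric}, Dafermos and Holzegel \cite{DH06} proved the following. Take smooth asymptotically flat data containing a trapped or marginally trapped orbit, with no antitrapped or marginally antitrapped orbit between it and the end. Then the maximal development has a complete null infinity, whose past is bounded by a regular event horizon. On this horizon, $r^2$ is at most the final Bondi mass. They deduced the orbital stability of the Schwarzschild metric, and left open whether these spacetimes settle down, and at what rate. Holzegel \cite{Ho10} then proved convergence, with polynomial rates, for \emph{small biaxial} perturbations of the Schwarzschild metric. We know of no convergence result for triaxial data, even small, or for large biaxial data.

In this article we treat triaxial data of arbitrary size. The properties of the spacetime that we use are collected in the next definition.

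\begin{defi}
\label{D:BH}
A \emph{black hole exterior} is a smooth solution of \eqref{eq_r}--\eqref{Ray} on $\DDD=[0,1]\times[0,v_\infty)$, $0<v_\infty\leq\infty$, such that:
\begin{enumerate}
\item $r_x>0$ on $\DDD$;
\item if $x>0$, then $r(x,v)\to\infty$ as $v\to v_\infty$, whereas $r(0,\cdot)$ is bounded;
\item $m(1,\cdot)$ is bounded from above.
\end{enumerate}
The ray $\{x=0\}$ is the \emph{event horizon}.
\end{defi}

We will see that the horizon radius $r_+=\lim_{v\to v_\infty}r(0,v)$ exists, as does the Bondi mass $M(x)=\lim_{v\to v_\infty}m(x,v)$ for $x>0$. Let
$$\kappa=\frac{e^{\omega}}{r_x},\qquad t(v)=2\int_0^v\kappa(0,v')\,dv',\qquad k(x,v)=\frac{\kappa(x,v)}{\kappa(0,v)}.$$
The coordinates $(t,r)$ are regular on the horizon, and in these coordinates
$$g=-k^2\Big(1-\frac m{r^2}\Big)dt^2+2k\,dt\,dr+\frac{r^2}{4}\sum_ie^{2b_i}\sigma_i^2.$$
The Schwarzschild metric of horizon radius $r_+$ corresponds to $k=1$, $m=r_+^2$, $b=0$.

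\begin{theo}
\label{T:main}
In any black hole exterior, $t\to\infty$ as $v\to v_\infty$, and for all $R>r_+$,
\begin{equation}
\label{CV_near}
\lim_{t\to\infty}\ \sup_{r\leq R}\Big(|b|+|\partial_rb|+|k-1|+|m-r_+^2|\Big)=0.
\end{equation}
Furthermore, if $R$ is large,
\begin{equation}
\label{CV_far}
\lim_{x\to0}\ \sup_{r\geq R}\Big(r|b|+|m-r_+^2|\Big)=0.
\end{equation}
The suprema are taken on the ingoing ray $t=\mathrm{const}$ and on the outgoing ray $x=\mathrm{const}$ respectively. In particular, the final Bondi mass $\lim_{x\to0}M(x)$ is equal to $r_+^2$.
\end{theo}

\begin{remark}
By \eqref{eq_r}, the horizon is red-shifting where $S(b)>0$ and blue-shifting where $S(b)<0$. The function $S$ is unbounded from below, and the mass gives no bound on $b$ at the horizon. The red-shift, which is the usual tool in this region, is therefore not available a priori. Theorem \ref{T:main} contains no subextremality assumption.
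\end{remark}

Our second result is quantitative. The Bondi time of the outgoing ray $x$ is $u(x)=\int_x^1\lim_{v\to v_\infty}(2e^\omega/r_v)\,dx'$.

\begin{theo}
\label{T:rate}
Assume in addition that, along the initial ray $x=1$ parametrized by $r$,
\begin{equation}
\label{weight}
\int^{\infty}r^2\big|\partial_r(r^{3/2}b)\big|^2\,dr<\infty.
\end{equation}
Then for all $R>r_+$ and $t\geq1$,
$$|b|+|\partial_rb|\leq \frac{C_R}{t},\qquad |k-1|+|m-r_+^2|\leq\frac{C_R}{t^2}\qquad\text{if }r\leq R.$$
If $R$ is large, then for $u\geq1$,
$$|b|\leq\frac{C}{ru},\qquad |m-r_+^2|\leq \frac{C}{u^2}\qquad\text{if }r\geq R.$$
\end{theo}

Condition \eqref{weight} holds for instance if $b$ vanishes for large $r$ on the initial ray.

In the developments considered in \cite{DH06}, the part of the exterior region lying to the future of a late outgoing ray and of a late ingoing ray satisfies Definition \ref{D:BH}. Hence:

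\begin{corol}
\label{C:trapped}
Consider smooth asymptotically flat triaxial Bianchi IX vacuum data that contain a trapped or marginally trapped orbit, with no antitrapped or marginally antitrapped orbit between it and the end. Then the exterior region of the maximal development converges to a Schwarzschild metric in the sense of Theorem \ref{T:main}. The Penrose inequality of \cite{DH06} becomes an equality in the limit.
\end{corol}

\begin{remark}
Definition \ref{D:BH} does not involve the interior of the spacetime, so the theorems also cover black holes that form from a regular centre. We prove nothing about spacetimes without an event horizon, and in particular about cosmic censorship. We do not estimate higher derivatives, and we do not claim that the rates are optimal.
\end{remark}

The system \eqref{eq_r}--\eqref{Ray} is invariant under the Lorentz boosts $(x,v)\mapsto(x/\Lambda,\Lambda v)$. The proof of Theorem \ref{T:main} relies on a classification of the solutions that are fixed by these boosts.

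\begin{theo}
\label{T:rigidity}
Let $(r,\omega,b)$ be a smooth solution of \eqref{eq_r}--\eqref{Ray} which depends only on $s=xv\in[0,s_*)$, with $s_*$ maximal, $r(0)=r_+>0$ and $\omega(0)=0$. Assume that $r'\geq0$ and that $m$ is bounded from above. Then $s_*=\infty$ and
$$b\equiv0,\qquad m\equiv r_+^2,\qquad e^{-\omega}r'\equiv \frac{2}{r_+},\qquad \lim_{s\to\infty}r(s)=\infty.$$
\end{theo}

This is the Schwarzschild metric in Kruskal coordinates. Theorem \ref{T:rigidity} is a no-hair theorem in the tradition of \cite{Be72,GIS03}, in which asymptotic flatness is replaced by a bound on the mass. This bound is needed, because of the squashed Kaluza--Klein black holes of \cite{IM06}.

We now outline the proofs. They parallel the scheme introduced by Duyckaerts, Kenig and Merle \cite{DKM12} for type II blow-up of the energy-critical wave equation, which builds on \cite{KM08}. In that scheme one extracts a limit along a sequence of times by means of the symmetries, and identifies it by a rigidity theorem. One then shows that no energy is left over, because any remainder could be followed along a \emph{channel of energy} into a region where there is no room for it.

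In the first step (Subsection \ref{SS:compact}) we boost the solution along the horizon. The Raychaudhuri equation forces $b$ to vary slowly in the logarithm of the affine parameter, whatever the sign of $S$. As a consequence, the boosted solutions converge to a boost-invariant one whenever $b$ stays bounded on the horizon along the sequence, and Theorem \ref{T:rigidity} applies. That a non-expanding bifurcate horizon generates a Killing field is known from \cite{FRW99}. Solving the equations sideways from the event horizon was used by Dafermos \cite{Da03} for time-periodic spacetimes.

The second step (Subsection \ref{SS:degenerate}) excludes $|b|\to\infty$ on the horizon, where compactness is lost. We prove a minimum principle that transports the collapse of one axis of the orbit from the horizon to large radii. This contradicts the finiteness of the mass.

The third step (Subsection \ref{SS:channel}) is the channel of energy. The exterior energy inequality of \cite{DKM12} is specific to odd space dimensions (see \cite{CKS14}) and cannot be used here. We follow the incoming energy backward in time to the far end of the initial ray, using an $r^2$-weighted multiplier of Dafermos and Rodnianski \cite{DR10} cut off along a cone.

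Theorem \ref{T:rate} is proved in Section \ref{S:rate}. We run our first and third steps along an extremal sequence of times, after dividing $b$ by its size. Section \ref{S:prelim} contains preliminaries. Section \ref{S:rigidity}, which does not depend on Sections \ref{S:CV} and \ref{S:rate}, proves Theorem \ref{T:rigidity}. Two estimates for the characteristic problem are proved in the appendix.

\subsection*{Notations}
A subscript $H$ denotes the restriction to the horizon, as in $b_H(v)=b(0,v)$. The positive constants $c$ and $C$ may depend on the solution and change from line to line.

\section{Preliminaries}
\label{S:prelim}

In Sections \ref{S:prelim}, \ref{S:CV} and \ref{S:rate}, we fix a black hole exterior.

\subsection{The curvature of the orbits}

Let $\beta=-b_3$ and let $2G$ be the third component of $\nabla S$. By \eqref{eq_b},
\begin{equation}
\label{eq_beta}
(r^3\beta_x)_v+(r^3\beta_v)_x=2e^\omega rG.
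\end{equation}

\begin{claim}
\label{C:S}
If $\beta\geq0$, then
\begin{equation}
\label{S_G}
S\leq 8e^{-\beta}-2e^{-4\beta},\qquad G\geq\frac83\big(e^{-\beta}-e^{-4\beta}\big).
\end{equation}
For all $b\neq0$, $S(b)<6$. Near $0$, $\nabla S=-16b+O(|b|^2)$.
\end{claim}

\begin{proof}
Write $2b_1=\beta+\xi$ and $2b_2=\beta-\xi$. Then
$$S=8e^{-\beta}\cosh\xi-2e^{-4\beta}-8e^{2\beta}\sinh^2\xi,\qquad G=-\tfrac13\partial_\beta S.$$
Since $0\leq\cosh\xi-1\leq\sinh^2\xi$, we obtain \eqref{S_G}. The function $8e^{-\beta}-2e^{-4\beta}$ is decreasing on $[0,\infty)$ and equals $6$ at $0$. If $b\neq0$, we can permute the indices so that $\beta>0$, and thus $S<6$. Finally, $S=6-8|b|^2+O(|b|^3)$ by Taylor's formula.
\end{proof}

\subsection{A few identities}

By \eqref{eq_r} and \eqref{Ray},
\begin{equation}
\label{mass}
\begin{aligned}
3m_x&=r^3e^{-\omega}r_v|b_x|^2+r(6-S)r_x,\\
3m_v&=r^3e^{-\omega}r_x|b_v|^2+r(6-S)r_v,
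\end{aligned}
\end{equation}
and
\begin{equation}
\label{kappa}
\partial_x\log\kappa=\frac{r|b_x|^2}{3r_x}.
\end{equation}
On a null ray of either family parametrized by $r$, \eqref{mass} reads
\begin{equation}
\label{mass_r}
3\,\partial_rm=r^3N|\partial_rb|^2+r(6-S).
\end{equation}

\begin{claim}
\label{C:far}
We have $r_v\geq 0$ on $\DDD$, and $r_v>0$ if $x>0$. The mass is bounded, and nondecreasing in $x$ and in $v$. There exists $R_*$ such that, if $x>0$ and $r\geq R_*$, then $N\geq\frac12$ and
\begin{equation}
\label{far}
r^2|b|^2\leq3\big(M(x)-m\big)\leq C.
\end{equation}
\end{claim}

\begin{proof}
If $r_v\leq0$ at some point, then by \eqref{Ray} $r_v\leq0$ at all later points of the outgoing ray. This is excluded if $x>0$, and $r_v\geq0$ on the horizon follows by continuity. By \eqref{mass} and Claim \ref{C:S}, $m_x$ and $m_v$ are nonnegative. Thus $m(0,0)\leq m\leq\sup m(1,\cdot)$, and $N\geq\frac12$ for large $r$.

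On an outgoing ray, \eqref{mass_r} then gives
\begin{equation}
\label{tail}
\int_r^\infty \rho^3|\partial_rb|^2\,d\rho\leq6\big(M(x)-m\big).
\end{equation}
Hence $b$ has a limit at infinity. This limit is $0$, since $r(6-S)$ is integrable. The Cauchy--Schwarz inequality yields \eqref{far}.
\end{proof}

\subsection{The horizon}

Reparametrizing $v$, we assume from now on that $\omega_H=0$, so that $v$ is an affine parameter on the horizon. Let $\ell=\log r$ and $Y=(\ell,\omega,b)$. Equations \eqref{eq_r}--\eqref{eq_omega} take the form
\begin{equation}
\label{eq_Y}
Y_{xv}=F(Y)+B(Y_x,Y_v),\qquad F(Y)=e^{\omega-2\ell}\Big(\frac S3,\,-S,\,-\frac{\nabla S}2\Big),
\end{equation}
where $B$ is a bilinear map with constant coefficients. Let
$$a(v)=r_H^{-2}\sum_ie^{4b_i(0,v)}\geq 3r_+^{-2}.$$
Since $\sum e^{-2b_i}\leq\sum e^{4b_i}$, we have
\begin{equation}
\label{bound_F}
|F(Y_H(v)+Z)|\leq Ca(v)\quad\text{if }|Z|\leq1.
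\end{equation}

\begin{claim}
\label{C:slow}
We have $\int_0^{v_\infty}(1+v)|Y_H'|^2\,dv<\infty$. For all $A>0$ and $v'\leq v$,
\begin{equation}
\label{slow1}
\exp\Big(A\int_{v'}^v|Y_H'|\Big)\leq C_A\Big(\frac{1+v}{1+v'}\Big)^{1/2}.
\end{equation}
If $v_\infty=\infty$, then for all $\eps\in(0,1)$,
\begin{equation}
\label{slow2}
\lim_{v\to\infty}\Big(v\,r_H'(v)+\int_{\eps v}^v|Y_H'|\Big)=0.
\end{equation}
\end{claim}

\begin{proof}
By \eqref{Ray}, $r_H''=-\frac13r_H|b_H'|^2$. Therefore
$$(1+v)r_H'(v)+\frac13\int_0^v(1+v')r_H|b_H'|^2\,dv'=r_H'(0)+r_H(v)-r_H(0)\leq C.$$
Since $r_H'$ is nonnegative and integrable, the first assertion follows. By the Cauchy--Schwarz inequality,
$$\Big(\int_{v'}^v|Y_H'|\Big)^2\leq\log\Big(\frac{1+v}{1+v'}\Big)\int_{v'}^{v_\infty}(1+v'')|Y_H'|^2\,dv''.$$
This gives \eqref{slow1} and the limit of the second term in \eqref{slow2}. For the first term, concavity gives $vr_H'(v)\leq2(r_H(v)-r_H(v/2))$.
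\end{proof}

\subsection{The characteristic problem}

The next two statements are proved in Appendix \ref{A:Goursat}.

\begin{lemma}
\label{L:Goursat}
Let $Z$ be a smooth vector-valued function on $[0,X]\times[v_0,v_1]$, and let $\mu(v)=\max_x|Z_x(x,v)|$.
\begin{enumerate}
\item If $|Z_{xv}|\leq p(v)+q(v)|Z_v|$, where $p,q\geq0$ and $Xq\leq K$, then
$$\mu(v)\leq\mu(v_0)+C_K\int_{v_0}^v\big(p(v')+q(v')|Z_v(0,v')|\big)\,dv'.$$
\item If $v_1-v_0\leq1$ and $|Z_{xv}|\leq L(|Z|+|Z_x|+|Z_v|)+\delta$, then
$$|Z|+|Z_x|\leq C_{L,X}\Big(\delta+\mu(v_0)+|Z(0,v_0)|+\int_{v_0}^{v_1}|Z_v(0,v)|\,dv\Big).$$
\end{enumerate}
\end{lemma}

\begin{prop}
\label{P:strip}
There exist $\delta_0>0$ and $C$ such that, in $\DDD$,
$$x(1+v)a(v)\leq\delta_0\ \Longrightarrow\ |Y_x(x,v)|\leq C(1+v)a(v).$$
\end{prop}

As a first consequence, $v_\infty=\infty$. Indeed, if $v_\infty$ were finite, then $Y_H$ and $a$ would be bounded by Claim \ref{C:slow}. By Proposition \ref{P:strip}, $r$ would be bounded on the rays $x=\mathrm{const}$ close to the horizon, contradicting Definition \ref{D:BH}.

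\section{Convergence to the Schwarzschild metric}
\label{S:CV}

This section contains the proof of Theorem \ref{T:main}. We admit Theorem \ref{T:rigidity} until Section \ref{S:rigidity}.

\subsection{Compactness along the horizon}
\label{SS:compact}

\begin{prop}
\label{P:compact}
Let $v_n\to\infty$ be such that $b_H(v_n)$ converges. Then the limit is $0$. Furthermore, let
$$Y_n(x,v)=Y(x/v_n,v_nv),$$
and let $Y_*(xv)$ be the Schwarzschild solution of Theorem \ref{T:rigidity}. Then $Y_n$, $\partial_xY_n$ and $\partial_vr_n$ converge to the corresponding quantities for $Y_*(xv)$, uniformly on $[0,X]\times[\eps,1]$, for all $X>0$ and $\eps\in(0,1)$.
\end{prop}

\begin{proof}
\EMPH{Step 1. The candidate limit}
Let $Y_*$ be the maximal solution, on an interval $[0,s_*)$, of
$$(sY_*')'=F(Y_*)+sB(Y_*',Y_*'),\qquad Y_*(0)=\lim_nY_H(v_n).$$
It is constructed near $0$ by iterating the formula
$$Y_*'(s)=\int_0^1\big[F(Y_*)+\sigma B(Y_*',Y_*')\big]_{\sigma=\lambda s}\,d\lambda,$$
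which also shows that it is smooth. Both $Y_*(xv)$ and $Y_n$ solve \eqref{eq_Y}.

\EMPH{Step 2. Convergence}
Fix $X<s_*$, and let $Z_n=Y_n-Y_*(xv)$ on $[0,X]\times[\eps,1]$. By \eqref{slow2},
$$|Z_n(0,\eps)|+\int_\eps^1|\partial_vZ_n(0,v)|\,dv\longrightarrow0.$$
In particular, $a(\eps v_n)$ has a limit that does not depend on $\eps$. If $\eps$ is small, depending on $X$, and $n$ is large, Proposition \ref{P:strip} applies at the points $(x/v_n,\eps v_n)$, $x\leq X$. It gives
$$\max_{x\leq X}|\partial_xZ_n(x,\eps)|\leq C_X\eps.$$

As long as $|Z_n|+|\partial_xZ_n|\leq1$, the bilinearity of $B$ implies
$$|\partial_x\partial_vZ_n|\leq L\big(|Z_n|+|\partial_xZ_n|+|\partial_vZ_n|\big),$$
where $L$ depends on $X$ but not on $\eps$ or $n$. By Lemma \ref{L:Goursat}(2) and a continuity argument in $v$,
$$\limsup_{n\to\infty}\ \max_{[0,X]\times[\eps,1]}\big(|Z_n|+|\partial_xZ_n|\big)\leq C_X\eps.$$
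We can now let $\eps\to0$, so that $Y_n$ and $\partial_xY_n$ converge uniformly on every such rectangle. The convergence of $\partial_vr_n$ follows by integrating \eqref{eq_r} in $x$, since $\partial_vr_n(0,v)\to0$ by \eqref{slow2}.

\EMPH{Step 3. Identification of the limit}
By Step 2, the inequality $r_x>0$, the bound on $m$ and the integrated form of the first equation in \eqref{Ray} pass to the limit. For a function of $xv$, the two equations in \eqref{Ray} are equivalent. Theorem \ref{T:rigidity} thus applies to $Y_*$. It shows that $b_*=0$ and $s_*=\infty$.
\end{proof}

\subsection{Exclusion of degenerate horizons}
\label{SS:degenerate}

\begin{prop}
\label{P:horizon}
We have $b_H(v)\to0$ as $v\to\infty$.
\end{prop}

\begin{proof}
By Proposition \ref{P:compact}, the continuous function $|b_H|$ has no limit point in $(0,\infty)$. It therefore tends either to $0$ or to $\infty$. We assume $|b_H|\to\infty$ and derive a contradiction. We will use that, by \eqref{eq_r},
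\begin{equation}
\label{nu_H}
0<(r^3)_x(0,v)=(r^3)_x(0,0)+\int_0^vr_HS(b_H)\,dv'.
\end{equation}

\EMPH{Step 1. One fixed axis collapses}
Suppose that the two smallest components of $b_H$ coincide at times $v_n\to\infty$. Up to a permutation, $b_H(v_n)=(2\lambda_n,-\lambda_n,-\lambda_n)$ with $\lambda_n\to\infty$. By \eqref{slow2} and the expression of $S$, we have $S(b_H)\to-\infty$ uniformly on $[v_n/2,v_n]$. Since $S\leq6$ on $[0,v_n/2]$, this contradicts \eqref{nu_H}.

Hence the index of the smallest component is constant for large $v$, and we can assume that it is $3$. Then $\beta_H\to\infty$.

\EMPH{Step 2. Lower bound on the source}
By \eqref{nu_H} and \eqref{S_G},
$$r_x(0,v)\leq C+C\int_0^ve^{-\beta_H}\,dv'.$$
Multiplying by $e^{\beta_H(v)}$ and using \eqref{slow1}, we obtain $e^{\beta_H}r_x(0,v)\leq C(1+v)$, that is,
\begin{equation}
\label{kappa_H}
\kappa_He^{-\beta_H}\geq\frac{c}{1+v}.
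\end{equation}

By \eqref{far}, we can fix $R>r_+$ such that $|b|<1$ wherever $r\geq R$. Let
$$\theta(x,v)=\beta(x,v)-\beta_H(v).$$
At a point where $r\leq R$, the Cauchy--Schwarz inequality and \eqref{kappa} give
$$\theta^2\leq\int_0^x\frac{r|b_x|^2}{r_x}\,dx'\int_0^x\frac{r_x}{r}\,dx'\leq C\log\frac{\kappa}{\kappa_H}.$$
If moreover $\beta\geq1$ at this point, then $G\geq2e^{-\beta}$ by \eqref{S_G}, and \eqref{kappa_H} yields
$$\kappa G\geq2\kappa_He^{-\beta_H}e^{c\theta^2-\theta}\geq\frac{c}{1+v}.$$
By \eqref{eq_beta}, at all points where $r\leq R$ and $\beta\geq1$,
\begin{equation}
\label{eq_theta}
\begin{aligned}
(r^3\theta_x)_v+(r^3\theta_v)_x&=(r^3)_x\Big(\frac{2\kappa G}{3r}-\beta_H'\Big)\\
&\geq-C_0(r^3)_x(1+v)(\beta_H')^2.
\end{aligned}
\end{equation}
The constant $C_0$ depends only on $R$ and on the solution.

\EMPH{Step 3. A minimum principle}
Let $\eta=r(0,0)^3/4$. By Claim \ref{C:slow}, we can choose $v_0$ so that $\beta_H\geq2$ on $[v_0,\infty)$ and
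$$C_0R^3\int_{v_0}^\infty(1+v)(\beta_H')^2\,dv\leq\eta.$$
Next choose $x_1>0$ so small that $r(x_1,v_0)<R$, $|\theta(\cdot,v_0)|<1$ on $[0,x_1]$, and
$$\int_0^{x_1}r^3|\theta_x|(x,v_0)\,dx\leq\eta.$$
Let $v_1$ be defined by $r(x_1,v_1)=R$. Then $r\leq R$ on $[0,x_1]\times[v_0,v_1]$. We claim that $\theta>-1$ on this rectangle.

If not, there is a point $(x,v)$ such that $\theta(x,v)=-1$ and $\theta\geq-1$ on $[0,x]\times[v_0,v]$. On this smaller rectangle $\beta\geq1$, so that \eqref{eq_theta} holds. We integrate \eqref{eq_theta} over it and use $\theta_H=0$:
$$\int_0^xr^3\theta_x(x',v)\,dx'+\int_{v_0}^vr^3\theta_v(x,v')\,dv'\geq-2\eta.$$
Now replace $\theta$ by $\theta+1$ in both integrals and integrate by parts. The function $\theta+1$ is nonnegative, vanishes at $(x,v)$ and equals $1$ on the horizon, while $r_x$ and $r_v$ are nonnegative. The first integral is thus at most $-r_H(v)^3$, and the second is nonpositive. We obtain $r_H(v)^3\leq2\eta$, which is false. This proves the claim.

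In particular $\beta(x_1,v_1)>1$, which contradicts the choice of $R$.
\end{proof}

\begin{proof}[Proof of \eqref{CV_near}]
By Proposition \ref{P:horizon}, Proposition \ref{P:compact} applies to every sequence $v_n\to\infty$. We use it on the line $v=1$. The quantities $m$, $k$ and $\partial_rb=b_x/r_x$ are invariant under boosts, $r_*'>0$, and $r_*(X)>R$ for large $X$. Therefore, uniformly in $\{r\leq R\}$,
\begin{equation}
\label{CV_kappa}
b\to0,\quad\partial_rb\to0,\quad m\to r_+^2,\quad v\kappa\to\frac{r_+}{2}\qquad\text{as }v\to\infty.
\end{equation}
The last limit shows that $k\to1$ and that $t\sim r_+\log v$.
\end{proof}

We record a further consequence of this convergence. For all $K>0$, in the region $\{x(1+v)\leq K\}$ of $\DDD$,
\begin{equation}
\label{coeffs}
|Y|\leq C_K,\qquad c_K\leq\frac{\ell_x}{1+v}\leq C_K,\qquad|\ell_v|\leq C_K\big(\ell_H'+x\big).
\end{equation}
The last bound is obtained by integrating \eqref{eq_r} in $x$.

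\subsection{The channel of energy and end of the proof}
\label{SS:channel}

Let $R_0>\max(R_*,r_+,r(1,0),1)$ be a large radius, to be fixed below. Set
$$\tau=\log(1+v).$$
The curve $r=R_0$ meets the initial ray $x=1$ at some $\tau_0>0$. For $\tau\geq\tau_0$, let $x(\tau)$ be the outgoing ray that crosses this curve at time $\tau$. The function $x(\tau)$ is decreasing, and by Proposition \ref{P:compact}, $e^\tau x(\tau)$ has a positive limit. Define
\begin{align*}
\EEE(\tau)&=M(x(\tau))-m_H(e^\tau-1),\\
D_R(\tau)&=\sup\Big\{|b|^2+\frac{|b_x|^2}{r_x^2}\ :\ v=e^\tau-1,\ r\leq R\Big\}.
\end{align*}
Thus $\EEE(\tau)$ is the mass carried by the ingoing ray from $r=R_0$ to the horizon and by the outgoing ray from $r=R_0$ to infinity. It is nonnegative, bounded and nonincreasing. Let $\psi=r^{3/2}b$.

\begin{prop}
\label{P:channel}
If $R_0$ is large, then for all $\tau_1\geq\tau_0$,
\begin{equation}
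\label{channel}
\EEE(\tau_1)\leq CD_{R_0}(\tau_1)+C\int_{\tau_0}^{\tau_1}\frac{D_{R_0}(\tau)}{(1+\tau_1-\tau)^2}\,d\tau+CT(\tau_1),
\end{equation}
where
$$T(\tau_1)=\int_{R_0}^\infty\min\Big(1,\frac{r^2}{\tau_1^2}\Big)|\partial_r\psi|^2\,dr$$
is computed on the initial ray $x=1$.
\end{prop}

\begin{proof}
\EMPH{Step 1. Bondi coordinates}
In $\{r\geq R_0\}$, we label the ray $x(\tau)$ by $\tau$ and use the coordinates $(\tau,r)$. Then
$$4e^\omega dx\,dv=-\Gamma^2Nd\tau^2-2\Gamma\,d\tau\,dr,\qquad\Gamma=\frac{2e^\omega|x'(\tau)|}{r_v}.$$
By \eqref{Ray}, $\partial_r\log\Gamma=\frac r3|b_r|^2$. By \eqref{tail} and \eqref{far},
$$\Gamma=\Gamma_\infty(\tau)\big(1+O(r^{-2})\big),\qquad N=1+O(r^{-2}),\qquad b=O(r^{-1}).$$
In Steps 1 and 2, the constants in the $O$ terms do not depend on $R_0$. On the curve $r=R_0$ we have $\Gamma=2(1+v)\kappa$, which tends to $r_+$ by \eqref{CV_kappa}. Hence
\begin{equation}
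\label{Gamma}
c\leq\Gamma_\infty(\tau)\leq C.
\end{equation}

Equations \eqref{eq_r} and \eqref{eq_b} become
\begin{gather*}
(\Gamma N)_r=\Gamma\Big(\frac{S}{3r}-\frac{2N}r\Big)=O(\Gamma_\infty r^{-3}),\\
2\psi_{\tau r}=(\Gamma N\psi_r)_r-\frac{\Gamma}{r^2}\Big[\Big(\frac S2-\frac{9N}4\Big)\psi-\frac12r^{3/2}\nabla S\Big].
\end{gather*}
By Claim \ref{C:S}, the second equation reads
\begin{equation}
\label{eq_psi}
2\psi_{\tau r}=(\Gamma N\psi_r)_r-\frac{35\,\Gamma_\infty}{4r^2}\psi+O\big(\Gamma_\infty r^{-3}|\psi|\big).
\end{equation}
By \eqref{tail} and Hardy's inequality, $\int_{R_0}^\infty(|\psi_r|^2+r^{-2}|\psi|^2)\,dr$ is bounded uniformly in $\tau$.

\EMPH{Step 2. The weighted estimate}
For $\tau_0\leq\tau\leq\tau_1$, let
$$\rho=R_0+\sigma(\tau_1-\tau),\qquad\chi=\min\Big(1,\frac{r(r+1)}{\rho(\rho+1)}\Big),\qquad I(\tau)=\int_{R_0}^\infty\chi|\psi_r|^2\,dr,$$
where $\sigma=\frac1{16}\inf\Gamma_\infty$. The weight satisfies
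\begin{equation}
\label{chi}
\Big(\frac{\chi}{r^2}\Big)_r\leq-\frac{\chi}{2r^4},\qquad\text{and}\qquad\chi_r\geq\frac\chi r,\quad\chi_\tau\leq2\sigma\chi_r\quad\text{if }r<\rho.
\end{equation}

Multiply \eqref{eq_psi} by $\chi\psi_r$ and integrate in $r$. There is no contribution from infinity, as one sees by inserting a cut-off at radius $L$ and letting $L\to\infty$, using the last bound of Step 1. The boundary term involving $|\psi_r|^2$ at $R_0$ is nonpositive. We obtain, in the integrated sense,
\begin{multline*}
I'\leq\int_{R_0}^\infty\Big(\chi_\tau-\frac{\Gamma N}{2}\chi_r\Big)|\psi_r|^2\,dr+\frac{35}8\Gamma_\infty\int_{R_0}^\infty\Big(\frac\chi{r^2}\Big)_r|\psi|^2\,dr\\
+\frac{35}8\Gamma_\infty\Big[\frac{\chi|\psi|^2}{r^2}\Big]_{r=R_0}+\int_{R_0}^\infty O\Big(\Gamma_\infty\frac{\chi}{r^3}\big(|\psi_r|^2+|\psi||\psi_r|\big)\Big)\,dr.
\end{multline*}
The last integrand is at most
$$2\Gamma_\infty\chi r^{-4}|\psi|^2+C_1\Gamma_\infty\chi r^{-2}|\psi_r|^2,$$
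with $C_1$ independent of $R_0$. By \eqref{chi}, the first of these two terms is absorbed by the second integral.

We now fix $R_0\geq8C_1$ so large that $\Gamma N\geq\Gamma_\infty/2$. Then, in the region $r<\rho$, the total coefficient of $|\psi_r|^2$ is at most $(\frac18-\frac14+\frac18)\Gamma_\infty\chi_r=0$. In the region $r>\rho$ it is at most $C\rho^{-2}$. Hence
$$I'\leq C\rho^{-2}\big(I+|b(\tau,R_0)|^2\big).$$

\EMPH{Step 3. Conclusion}
The integral of $\rho^{-2}$ over $[\tau_0,\tau_1]$ is bounded. Moreover $\chi=1$ at $\tau=\tau_1$, and $I(\tau_0)\leq CT(\tau_1)$. By Gronwall's lemma, $\int_{R_0}^\infty|\psi_r(\tau_1,r)|^2dr$ is bounded by the last two terms of \eqref{channel}.

By \eqref{mass_r} and Hardy's inequality,
$$M(x(\tau_1))-m(\tau_1,R_0)\leq C\int_{R_0}^\infty|\psi_r(\tau_1,r)|^2\,dr+C|b(\tau_1,R_0)|^2.$$
Finally, \eqref{mass_r} on the ingoing ray gives $m(\tau_1,R_0)-m_H\leq CD_{R_0}(\tau_1)$.
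\end{proof}

\begin{proof}[Proof of \eqref{CV_far}]
By \eqref{CV_near}, $D_{R_0}(\tau)\to0$. By dominated convergence, $T(\tau)\to0$. Proposition \ref{P:channel} thus shows that $\EEE(\tau)\to0$.

On the part $r\geq R_0$ of the ray $x(\tau)$, both $m$ and $r_+^2=\lim m_H$ lie between $m_H(e^\tau-1)$ and $M(x(\tau))$. Together with \eqref{far}, this gives
\begin{equation}
\label{far_E}
r^2|b|^2+|m-r_+^2|\leq4\,\EEE(\tau).
\end{equation}
The proof of Theorem \ref{T:main} is complete.
\end{proof}

\section{Rate of convergence}
\label{S:rate}

We keep the notations of Subsection \ref{SS:channel}. In this section $b_H$ is considered as a function of $\tau$, and a dot denotes $\partial_\tau$. The mass recently lost through the horizon and through infinity is measured by
$$J(\tau)=e^{-\tau}+\int_{\tau_0}^\tau e^{-(\tau-\tau')}\big(\EEE(\tau')-\EEE(\tau)\big)\,d\tau'.$$
Since $\EEE$ is nonincreasing, we have for all $L\geq0$ and $\tau\geq\tau_0+L+1$,
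\begin{equation}
\label{J_shift}
J(\tau-L)\leq e^LJ(\tau),\qquad\EEE(\tau-L)-\EEE(\tau)\leq C_LJ(\tau).
\end{equation}
By \eqref{mass} and \eqref{coeffs}, $m_H'(v)\geq c(1+v)|\partial_vb_H|^2$. Therefore
\begin{equation}
\label{flux}
\int_{\tau'}^\tau|\dot b_H|^2\leq C\big(\EEE(\tau')-\EEE(\tau)\big),\qquad\tau_0\leq\tau'\leq\tau.
\end{equation}

\subsection{Control by the flux}

\begin{lemma}
\label{L:upper}
Let $K>0$. If $x(1+v)\leq K$ and $\tau=\log(1+v)\geq\tau_0$, then
$$|b|^2+\frac{|b_x|^2}{(1+v)^2}\leq C_K\big(|b_H(\tau)|^2+J(\tau)\big).$$
In particular, $D_R\leq C_R(|b_H|^2+J)$ for all $R$.
\end{lemma}

\begin{proof}
Fix $v_1=e^{\tau_1}-1$. Let $X=\min(1,K/(1+v_1))$ and $\mu(v)=\max_{x\leq X}|b_x|$. Then $|b|\leq|b_H|+X\mu$. By \eqref{eq_b} and \eqref{coeffs}, on $[0,X]\times[0,v_1]$,
$$|b_{xv}|\leq C\big(|b_H|+(X+\ell_H')\mu\big)+C(1+v)|b_v|.$$
The integral of $X+\ell_H'$ over $[0,v_1]$ is bounded. By Lemma \ref{L:Goursat}(1) and Gronwall's lemma,
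$$\mu(v_1)\leq C+C\int_0^{\tau_1}e^{\tau}\big(|b_H|+|\dot b_H|\big)\,d\tau.$$
Since $|b_H(\tau)|\leq|b_H(\tau_1)|+\int_\tau^{\tau_1}|\dot b_H|$, we deduce
$$e^{-\tau_1}\mu(v_1)\leq Ce^{-\tau_1}+C|b_H(\tau_1)|+C\int_0^{\tau_1}e^{-(\tau_1-\tau)}|\dot b_H|\,d\tau.$$
By the Cauchy--Schwarz inequality, Fubini's theorem and \eqref{flux}, the square of the last integral is at most $CJ(\tau_1)$.
\end{proof}

The next proposition removes the term $|b_H|^2$. It is a quantitative form of the rigidity step.

\begin{prop}
\label{P:observ}
For all $R>r_+$ and $\eta>0$, there exists $C$ such that
$$D_R(\tau)\leq\eta\,\EEE(\tau)+CJ(\tau),\qquad\tau\geq\tau_0.$$
\end{prop}

\begin{proof}
If not, there is a sequence $\tau_n$ such that $D_R(\tau_n)>\eta\EEE(\tau_n)+nJ(\tau_n)$. Necessarily $\tau_n\to\infty$. Let $\lambda_n=|b_H(\tau_n)|$. By Lemma \ref{L:upper}, for large $n$,
\begin{equation}
\label{normal}
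J(\tau_n)=o(\lambda_n^2),\qquad\EEE(\tau_n)\leq C_2\lambda_n^2,
\end{equation}
where $C_2$ depends on $R$ and $\eta$. Let $v_n=e^{\tau_n}-1$ and
$$\tilde b_n(x,v)=\lambda_n^{-1}\,b(x/v_n,v_nv).$$
Extracting a subsequence, we can assume that $\tilde b_n(0,1)$ converges to a unit vector $e$.

\EMPH{Step 1. The linear limit}
Let $\Phi$ be the smooth solution of
$$(s\,r_*^3\Phi')'=8e^{\omega_*}r_*\Phi,\qquad\Phi(0)=1.$$
It is increasing, so that $\Phi\geq1$. The function $\Phi(xv)e$ solves the linearization of \eqref{eq_b} at the Schwarzschild solution.

Fix $X>0$ and $\eps\in(0,1)$. By Propositions \ref{P:compact} and \ref{P:horizon} and Claim \ref{C:S}, $\tilde b_n$ solves on $[0,X]\times[\eps,1]$ a linear equation whose coefficients converge uniformly to those of this linearization. Thus $Z_n=\tilde b_n-\Phi(xv)e$ satisfies, for large $n$,
$$|\partial_x\partial_vZ_n|\leq L\big(|Z_n|+|\partial_xZ_n|+|\partial_vZ_n|\big)+o(1),$$
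with $L$ independent of $\eps$. By \eqref{flux}, \eqref{J_shift} and \eqref{normal},
$$|Z_n(0,\eps)|+\int_\eps^1|\partial_vZ_n(0,v)|\,dv\longrightarrow0.$$
Lemma \ref{L:upper} at $v=\eps v_n$, together with \eqref{J_shift} and \eqref{normal}, then gives
$$\limsup_{n\to\infty}\ \max_{x\leq X}|\partial_xZ_n(x,\eps)|\leq C_X\eps.$$
Applying Lemma \ref{L:Goursat}(2) and letting $\eps\to0$, we obtain $\tilde b_n(X,1)\to\Phi(X)e$.

\EMPH{Step 2. Contradiction}
Take $X$ such that $r_*(X)>R_0$. The point $(X/v_n,v_n)$ lies on the outgoing ray $x(\tau_n')$ for some $\tau_n'\in[\tau_n-L_X,\tau_n]$, where $L_X$ does not depend on $n$. By \eqref{far_E}, \eqref{J_shift} and \eqref{normal}, at this point,
$$r^2|b|^2\leq4\,\EEE(\tau_n')\leq\big(4C_2+o(1)\big)\lambda_n^2.$$
By Step 1, $r_*(X)^2\leq r_*(X)^2\Phi(X)^2\leq4C_2$. This is false for large $X$.
\end{proof}

\subsection{End of the proof of Theorem \ref{T:rate}}

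Write $D=D_{R_0}$. By \eqref{weight}, $T(\tau)\leq C\tau^{-2}$. We first prove
\begin{equation}
\label{decay_E}
\EEE(\tau)\leq C\tau^{-2}.
\end{equation}
If this fails, we can choose $\tau_n\to\infty$ such that, with $\EEE_n=\EEE(\tau_n)$,
\begin{equation}
\label{extremal}
\tau_n^2\EEE_n\to\infty,\qquad\tau^2\EEE(\tau)\leq\Big(1+\frac1n\Big)\tau_n^2\EEE_n\quad\text{for }\tau_0\leq\tau\leq\tau_n.
\end{equation}

\EMPH{Step 1. The local energy is negligible}
If $\tau_n/2\leq\tau\leq\tau_n$, then by \eqref{extremal},
$$\EEE(\tau)-\EEE_n\leq C\Big(\frac1n+\frac{\tau_n-\tau}{\tau_n}\Big)\EEE_n.$$
Consequently
$$J(\tau_n)\leq Ce^{-\tau_n/2}+C\Big(\frac1n+\frac1{\tau_n}\Big)\EEE_n=o(\EEE_n).$$
By \eqref{J_shift} and Proposition \ref{P:observ} with $\eta$ arbitrarily small, we get for all $L>0$,
\begin{equation}
\label{D_near}
\sup_{\tau_n-L\leq\tau\leq\tau_n}D(\tau)=o(\EEE_n).
\end{equation}
On the other hand, \eqref{extremal} and Proposition \ref{P:observ} with $\eta=1$ give
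\begin{equation}
\label{D_all}
D(\tau)\leq C\,\frac{\tau_n^2\EEE_n}{\tau^2},\qquad\tau_0\leq\tau\leq\tau_n.
\end{equation}

\EMPH{Step 2. Use of the channel}
Apply \eqref{channel} with $\tau_1=\tau_n$. Fix a large $L$ and split the integral at $L$ and at $\tau_n-L$.
\begin{itemize}
\item Since $D$ is bounded, the interval $[\tau_0,L]$ contributes at most $C_L\tau_n^{-2}=o(\EEE_n)$.
\item By \eqref{D_all}, the interval $[L,\tau_n-L]$ contributes at most $C\EEE_n/L$.
\item By \eqref{D_near}, the interval $[\tau_n-L,\tau_n]$ contributes $o(\EEE_n)$.
\end{itemize}
The terms $D(\tau_n)$ and $T(\tau_n)$ are also $o(\EEE_n)$. Hence $\EEE_n\leq(C/L+o(1))\EEE_n$. This is a contradiction if $L$ is large, and \eqref{decay_E} is proved.

\EMPH{Step 3. Pointwise bounds}
By \eqref{decay_E}, $J(\tau)\leq C\tau^{-2}$. Proposition \ref{P:observ} then gives $D_R(\tau)\leq C_R\tau^{-2}$ for all $R$. By \eqref{kappa} and \eqref{mass_r}, in $\{r\leq R\}$,
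$$|k-1|+|m-r_+^2|\leq C_RD_R+\EEE.$$
Since $t\sim r_+\tau$, this proves the estimates for $r\leq R$.

The Bondi time of the ray $x(\tau)$ satisfies $du=\Gamma_\infty\,d\tau$. By \eqref{Gamma}, it is comparable to $\tau-\tau_0$. The estimates for $r\geq R_0$ now follow from \eqref{far_E} and \eqref{decay_E}.\qed

\section{Classification of boost-invariant solutions}
\label{S:rigidity}

We now prove Theorem \ref{T:rigidity}. In this section a dot denotes $s\frac{d}{ds}$, and $A=se^\omega$. Equations \eqref{eq_r}--\eqref{Ray} become
\begin{gather}
\label{ODE1}
(r^3)^{\cdot\cdot}=ArS,\qquad(r^3\dot b)^{\cdot}=-\tfrac12Ar\nabla S,\\
\label{ODE2}
\ddot\omega=-\frac{AS}{r^2}+\frac{6\dot r^2}{r^2}-|\dot b|^2,\qquad\Big(\frac{\dot r}{A}\Big)^{\cdot}=-\frac{r|\dot b|^2}{3A}.
\end{gather}

\EMPH{Step 1. A first integral}
Let $\nu=\dot A/A=1+\dot\omega$. The second equation in \eqref{ODE2} reads $\ddot r=\nu\dot r-\frac r3|\dot b|^2$. Eliminating $S$ between \eqref{ODE1} and \eqref{ODE2}, we find
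$$\dot\nu=-\frac{3\ddot r}{r}-|\dot b|^2=-3\nu\frac{\dot r}{r}.$$
Since $\nu(0)=1$ and $r\geq r_+$,
\begin{equation}
\label{Komar}
\frac{\dot A}{A}=\frac{r_+^3}{r^3}\in(0,1].
\end{equation}
This is the conservation of the Komar integral.

\EMPH{Step 2. The solution is global}
Assume $s_*<\infty$, and consider the interval $[s_*/2,s_*)$. By \eqref{Komar}, $\omega$ and $\dot\omega$ are bounded on it. The function $\dot r/A$ is nonnegative and nonincreasing. Hence $\dot r$ and $r$ are bounded, and by \eqref{ODE2}, $|\dot b|^2$ is integrable. Thus $b$ is bounded, and so is $\dot b$ by \eqref{ODE1}. The solution extends beyond $s_*$, a contradiction.

\EMPH{Step 3. Vanishing of $b(0)$}
Assume $b(0)\neq0$. After a permutation of the indices, $\beta(0)>0$. We have $(r^3\dot\beta)^\cdot=ArG$, and $G>0$ where $\beta>0$ by \eqref{S_G}. Therefore $r^3\dot\beta$ is positive and increasing on $(0,\infty)$, and $\beta\geq\beta(0)$.

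By \eqref{S_G} again, $6-S\geq c$. By \eqref{mass}, $m'\geq c\,rr'$. Since $m$ is bounded from above, $r$ is bounded. It follows that $|\dot b|\geq\dot\beta\geq c$ for $s\geq1$.

By \eqref{Komar}, $A(s)/A(\sigma)\geq s/\sigma$ for $\sigma\geq s$. Integrating the second equation in \eqref{ODE2} from $s\geq1$ to infinity, and using $\dot r\geq0$, we obtain
$$\dot r(s)\geq\int_s^\infty\frac{r|\dot b|^2}{3}(\sigma)\,\frac{A(s)}{A(\sigma)}\,\frac{d\sigma}{\sigma}\geq c\int_s^\infty\frac{s}{\sigma^2}\,d\sigma=c.$$
Thus $r$ is unbounded, a contradiction.

\EMPH{Step 4. End of the proof}
Since $b(0)=0$ and $|\nabla S|\leq C|b|$ on bounded sets, the second equation in \eqref{ODE1} and Gronwall's lemma give $b\equiv0$. By \eqref{mass}, $m\equiv m(0)=r_+^2$. By \eqref{ODE2}, $e^{-\omega}r'=\dot r/A$ is constant, and the first equation in \eqref{ODE1} at $s=0$ shows that this constant is $2/r_+$. The identity $N=\dot r^2/A$ then becomes
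$$\dot r=\frac{r_+}{2}\Big(1-\frac{r_+^2}{r^2}\Big).$$
Since $r>r_+$ for $s>0$, this implies $r\to\infty$.\qed

\appendix

\section{Estimates for the characteristic problem}
\label{A:Goursat}

\begin{proof}[Proof of Lemma \ref{L:Goursat}]
For fixed $v$, Gronwall's lemma in $x$ gives
$$|Z_v|\leq e^K\big(|Z_v(0,v)|+Xp\big).$$
Inserting this bound in the assumption of (1), we get
$$|Z_{xv}|\leq(1+Ke^K)p+e^Kq|Z_v(0,v)|.$$
Point (1) follows by integration in $v$.

For (2), note that $|Z|\leq|Z(0,v)|+X\mu$. We can thus apply (1) with $q=L$ and $p=\delta+L|Z(0,v)|+L(1+X)\mu$, and conclude by Gronwall's lemma in $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:strip}]
Fix $v_1$, and let
$$X=\frac{\delta_0}{(1+v_1)a(v_1)},\qquad\mu(v)=\max_{x\leq X}|Y_x(x,v)|.$$
If $\delta_0$ is small, then $X\leq1$ and $X\mu(0)\leq\frac12$.

Let $v\leq v_1$ be such that $X\mu\leq1$ on $[0,v]$. Then $|Y-Y_H|\leq1$ on $[0,X]\times[0,v]$. By \eqref{eq_Y} and \eqref{bound_F}, $|Y_{xv}|\leq Ca+C\mu|Y_v|$ on this rectangle. Lemma \ref{L:Goursat}(1) yields
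$$\mu(v)\leq\mu(0)+C\int_0^v\big(a+\mu|Y_H'|\big)\,dv'.$$
The definition of $a$ shows that
$$a(v')\leq a(v)\exp\Big(C\int_{v'}^v|Y_H'|\Big),\qquad v'\leq v.$$
By Gronwall's lemma and \eqref{slow1},
$$\mu(v)\leq C(1+v)^{1/2}+Ca(v)\int_0^v\Big(\frac{1+v}{1+v'}\Big)^{1/2}dv'\leq C(1+v)a(v).$$
Using \eqref{slow1} once more, $(1+v)a(v)\leq C(1+v_1)a(v_1)$. Hence $X\mu(v)\leq C\delta_0$, where $C$ does not depend on $v_1$ or $\delta_0$.

We choose $\delta_0$ such that $C\delta_0\leq\frac12$. By continuity, $X\mu\leq1$ on the whole interval $[0,v_1]$. The above bound on $\mu$ thus holds at $v=v_1$, which is the desired estimate.
\end{proof}

\begin{thebibliography}{DHRT21}

\bibitem[Be72]{Be72}
J.~D. Bekenstein, Nonexistence of baryon number for static black holes, \emph{Phys. Rev. D} 5 (1972), 1239--1246.

\bibitem[BCS05]{BCS05}
P.~Bizo\'n, T.~Chmaj and B.~G. Schmidt, Critical behavior in vacuum gravitational collapse in $4+1$ dimensions, \emph{Phys. Rev. Lett.} 95 (2005), 071102.

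\bibitem[BCS06]{BCS06}
P.~Bizo\'n, T.~Chmaj and B.~G. Schmidt, Codimension-two critical behavior in vacuum gravitational collapse, \emph{Phys. Rev. Lett.} 97 (2006), 131101.

\bibitem[Ch87]{Ch87}
D.~Christodoulou, A mathematical theory of gravitational collapse, \emph{Comm. Math. Phys.} 109 (1987), 613--647.

\bibitem[CKS14]{CKS14}
R.~C\^ote, C.~Kenig and W.~Schlag, Energy partition for the linear radial wave equation, \emph{Math. Ann.} 358 (2014), 573--607.

\bibitem[Da03]{Da03}
M.~Dafermos, On ``time-periodic'' black-hole solutions to certain spherically symmetric Einstein-matter systems, \emph{Comm. Math. Phys.} 238 (2003), 411--427.

\bibitem[DH06]{DH06}
M.~Dafermos and G.~Holzegel, On the nonlinear stability of higher dimensional triaxial Bianchi-IX black holes, \emph{Adv. Theor. Math. Phys.} 10 (2006), 503--523.

\bibitem[DHRT21]{DHRT21}
M.~Dafermos, G.~Holzegel, I.~Rodnianski and M.~Taylor, The non-linear stability of the Schwarzschild family of black holes, arXiv:2104.08222.

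\bibitem[DR05]{DR05}
M.~Dafermos and I.~Rodnianski, A proof of Price's law for the collapse of a self-gravitating scalar field, \emph{Invent. Math.} 162 (2005), 381--457.

\bibitem[DR10]{DR10}
M.~Dafermos and I.~Rodnianski, A new physical-space approach to decay for the wave equation with applications to black hole spacetimes, in \emph{XVIth International Congress on Mathematical Physics}, World Scientific, 2010, 421--432.

\bibitem[DKM12]{DKM12}
T.~Duyckaerts, C.~Kenig and F.~Merle, Universality of the blow-up profile for small type II blow-up solutions of the energy-critical wave equation: the nonradial case, \emph{J. Eur. Math. Soc.} 14 (2012), 1389--1454.

\bibitem[FRW99]{FRW99}
H.~Friedrich, I.~R\'acz and R.~M. Wald, On the rigidity theorem for spacetimes with a stationary event horizon or a compact Cauchy horizon, \emph{Comm. Math. Phys.} 204 (1999), 691--707.

\bibitem[GIS03]{GIS03}
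G.~W. Gibbons, D.~Ida and T.~Shiromizu, Uniqueness and non-uniqueness of static vacuum black holes in higher dimensions, \emph{Prog. Theor. Phys. Suppl.} 148 (2003), 284--290.

\bibitem[Ho10]{Ho10}
G.~Holzegel, Stability and decay rates for the five-dimensional Schwarzschild metric under biaxial perturbations, \emph{Adv. Theor. Math. Phys.} 14 (2010), 1245--1372.

\bibitem[IM06]{IM06}
H.~Ishihara and K.~Matsuno, Kaluza--Klein black holes with squashed horizons, \emph{Prog. Theor. Phys.} 116 (2006), 417--422.

\bibitem[KM08]{KM08}
C.~Kenig and F.~Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, \emph{Acta Math.} 201 (2008), 147--212.

\bibitem[KS23]{KS23}
S.~Klainerman and J.~Szeftel, Kerr stability for small angular momentum, \emph{Pure Appl. Math. Q.} 19 (2023), 791--1678.

\end{thebibliography}

\end{document}
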